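# Spectral independence implies deterministic approximate counting in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the partition function of a permissive bounded-degree spin system can be approximated deterministically in quasi-polynomial time whenever its Glauber dynamics has a spectral gap of optimal order under all pinnings. Multi-spin interactions and hard constraints are allowed. No zero-free region, spatial mixing or coupling is assumed, and the theorem applies in regimes where these fail. The same method handles every Ising model whose interaction matrix has spectral width bounded below 1, with arbitrary degrees and external fields. This reaches the NP-hardness threshold.

## 1. Introduction

Barvinok [Ba26] finds a zero-free region for partition functions with multi-spin interactions and deduces a deterministic quasi-polynomial approximation algorithm. Randomized algorithms need less than zero-freeness: rapid mixing suffices. We show that an optimal spectral gap suffices for deterministic algorithms too.

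### Results

Let $V$ be a set of $n$ vertices and $q\ge2$. A *spin system* gives $x\in[q]^V$ the weight $w(x)=\prod_e w_e(x_e)$, where each factor depends on the spins in a set $e\subseteq V$. Put $Z=\sum_xw(x)$ and $\mu=w/Z$. Two vertices are adjacent if they share a factor. A *pinning* $\tau$ assigns spins to some vertices. It is *feasible* if no factor inside its domain vanishes. We assume:

- **(S1)** Every vertex lies in at most $\Delta$ factors and has at most $\Delta$ neighbours. All factors take values in $\{0\}\cup[b,1]$.
- **(S2)** The system is *permissive*: in any configuration, the spin at any vertex $v$ can be reset so that all factors containing $v$ are nonzero.
- **(S3)** For every feasible $\tau$ and every $f$, the conditional measure $\mu^\tau$ satisfies $\gamma\operatorname{Var}f\le\sum_v\mathbb E\operatorname{Var}_vf$. Here $\operatorname{Var}_v$ is the variance given all spins other than that at $v$.

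By (S2), a feasible pinning extends greedily to a configuration of positive weight, so $\mu^\tau$ is defined. For pairwise systems satisfying (S1)–(S2) whose Glauber dynamics is irreducible under all pinnings, (S3) is equivalent to spectral independence in the sense of [ALO], by [CLV21] and [AJKPV].

Running times below omit a polynomial factor in the bit length of the input.

**Theorem 1.** There is an absolute constant $c$ with the following property. For fixed $q,\Delta$ and $b,\gamma>0$, a deterministic algorithm approximates $Z$ within relative error $\varepsilon$, for every system satisfying (S1)–(S3), in time $\exp(O(\log^c(n/\varepsilon)))$.

**Theorem 2.** Fix $\kappa>0$. Let $J$ be any real symmetric $n\times n$ matrix with $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\kappa$, and let $h\in\mathbb R^n$. A deterministic algorithm approximates
$$\sum_{x\in\{\pm1\}^n}e^{\langle x,Jx\rangle/2+\langle h,x\rangle}$$
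within relative error $\varepsilon$ in time $\exp(O(\log^c(n/\varepsilon)))$.

**Corollary 3.** Fix $\Delta,q,z$ and $\kappa>0$. Let $G$ have maximum degree at most $\Delta$ and least adjacency eigenvalue $-\vartheta$. The same time bound holds for deterministically approximating:

1. the number of proper $q$-colourings, if $q\ge\Delta+2\vartheta+1$;
2. the number of proper $q$-edge-colourings, if $q\ge2\Delta+3$;
3. the hard-core partition function at fugacity $z$, if $z(\vartheta-1)\le1-\kappa$.

### Previous work

The standard deterministic methods use correlation decay [We] or zero-freeness [Ba16, PR]. The closest general result is due to Chen, Feng, Guo, Zhang and Zou [CFGZZ], who obtain a polynomial-time scheme for permissive bounded-degree systems from *coupling independence*. Shao and Shi [SS] derive zero-freeness from coupling independence for Potts and Holant models. Yin and Zhang [YZ] remove the degree bound for several models in their uniqueness regimes.

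Coupling independence bounds the absolute row sums of the influence matrix, and so does zero-freeness in a uniform polydisc of fields [CLV24]. Spectral independence bounds only its eigenvalues, which is strictly weaker. For example, Corollary 3(3) allows fugacity of order $\Delta^{-1/2}$ on all graphs with $\vartheta=O(\sqrt\Delta)$. This is far beyond the uniqueness threshold $\approx e/\Delta$, and there the row sums are unbounded already on trees. To our knowledge, no subexponential deterministic algorithm was known under (S1)–(S3).

For edge colourings, the previous deterministic bound we know of is $q\ge3\Delta$ [CWZZ]. The gaps behind Corollary 3 are due to Haqi [Ha] and to Chen, Chen, Chen, Yin and Zhang [CCCYZ]. Recent gap bounds for vertex colourings [CL, LO, Ya] go below the deterministic threshold $1.809\Delta$ of [CFGZZ]. Theorem 1 derandomizes any such bound that holds under pinnings.

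Under the hypothesis of Theorem 2, randomized algorithms follow from [BB, EKZ]. For any fixed width above 1 the problem is NP-hard [GKK]. Beyond uniqueness regimes, deterministic algorithms were known for random couplings [BHLLR, HLMM], and for zero field with entries $O(1/n)$ [Yi].

Our running time is quasi-polynomial, and we do not optimize $c$. Whether it can be made polynomial remains open.

### Method

We write $Z$ as a bounded number of nested, strongly log-concave Gaussian integrals (§§4–5). This is a localization scheme in the spirit of [CE], designed so that only the gap under pinnings is needed. We evaluate the integrals by Langevin dynamics, replacing the Gaussian noise by a small distribution with the same low moments (§3).

The replacement works for two reasons. Every iterate is a smooth function of the noise, with dimension-free bounds, so it is close in mean square to a low-degree polynomial. Moreover, these polynomials nearly solve a *contractive* recursion, and the smallness of the residual is itself a statement about low moments. The residual thus plays the role of the sandwiching polynomials of [Baz].

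## 2. Smooth maps and polynomial approximation

For $F:\mathbb R^d\to\mathbb R^{d'}$, regard $D^kF(y)$ as a linear map from the Hilbert tensor power $(\mathbb R^d)^{\otimes k}$ to $\mathbb R^{d'}$, with its operator norm. For scalar $F$ this is the Hilbert–Schmidt norm of the tensor. Put
$$N_F(y;t)=\sum_{k\ge1}\|D^kF(y)\|\frac{t^k}{k!^2}.$$
For $A\ge1$, call $F$ *$A$-smooth at $y$* if $N_F(y;1/A)\le1$, and *$A$-smooth* if this holds everywhere. This implies $\|D^kF\|\le A^kk!^2$. Conversely, those bounds imply $2A$-smoothness.

Operator norms multiply under tensor products, so Faà di Bruno's formula gives
$$\frac{\|D^k(F\circ G)\|}{k!}\le\sum_j\frac{\|D^jF\|}{j!}\sum_{\substack{k_1+\dots+k_j=k\\k_i\ge1}}\prod_i\frac{\|D^{k_i}G\|}{k_i!}.$$
Since $j!\prod_i k_i!\le k!$, we obtain
$$N_{F\circ G}(y;t)\le N_F\big(G(y);N_G(y;t)\big).\tag{1}$$
We use the following facts, with dimension-free constants $C$ that may change from line to line.

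- Sums, concatenations and compositions of boundedly many $C$-smooth maps are $C$-smooth. So are arbitrary averages.
- Call a map *local* if each output depends on at most $C$ inputs and each input affects at most $C$ outputs. A local map with $C$-smooth coordinates is $C$-smooth. Indeed, its outputs split into boundedly many groups within which they have disjoint inputs, and hence orthogonal derivative tensors.
- The usual cutoff functions built from $e^{-1/x}$ are $C$-smooth.

Unless another measure is named, expectations and $L^p$ norms in §§2–3 refer to the standard Gaussian measure, in any dimension. Write $f=\sum_lf_l$ for the decomposition by Hermite degree. A *multiplier of degree $K$* is an operator $Pf=\sum_{l\le K}c_lf_l$ with real $c_l$ and $c_0=1$. It acts coordinatewise on vectors and commutes with integrating out variables.

**Lemma 4.** For $A\ge2$ and $0<\delta<1/2$ there is a multiplier $P$ of degree $(A\log(1/\delta))^{O(1)}$ with the following property. If $\|f-\mathbb Ef\|_8\le A$ and $(\mathbb E\|D^kf\|^2)^{1/2}\le A^kk!^2$ for all $k\ge1$, then $\|f-Pf\|_4\le\delta$.

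*Proof.* After centring and rescaling, assume $\|f\|_8\le1$ and aim for error $\delta/A$. Let $T_zf=\sum_lz^lf_l$. Put
$$k=\lceil\log_2(4A/\delta)\rceil,\qquad\theta=2^{-11}A^{-2}k^{-4},\qquad g=(I-T_{e^{-\theta}})^kf.$$
We have $\mathbb E\|D^kf\|^2=\sum_l(l)_k\|f_l\|_2^2$, where $(l)_k$ is the falling factorial. Also $l^k\le(2k)^k+2^k(l)_k$. Hence
$$\|g\|_2^2\le\sum_l(\theta l)^k\|f_l\|_2^2\le2(2\theta A^2k^4)^k=2^{1-10k}.$$
Since $\|g\|_8\le2^k$, Hölder's inequality gives $\|g\|_4\le\|g\|_2^{1/3}\|g\|_8^{2/3}\le2^{1-k}$.

Now $f-g$ is a combination of functions $T_zf$ with $0<z\le e^{-\theta}$, whose coefficients have total absolute value at most $2^k$. We approximate each of them by a vector-valued form of Barvinok's interpolation [Ba16].

For $|z|<1/2$, the hypercontractive bound $\|f_l\|_4\le3^{l/2}\|f_l\|_2$ gives $\|T_zf\|_4\le C$. The same bound holds for $z=e^{-t}$ with $|\arg t|<\pi/8$. Indeed, by Stein's theorem a symmetric Markov semigroup is bounded and analytic on $L^4$ in this sector [St, Ch. III, §2].

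The union of these two regions is open and contains $[0,1)$ and a sector at $1$. So for a small absolute $\alpha>0$ it contains the image of the unit disc under $\varphi(u)=1-(1-u)^\alpha$. By Cauchy's formula, the Taylor coefficients of $u\mapsto T_{\varphi(u)}f$ have $L^4$ norm at most $C$. Since $\varphi(0)=0$, the $j$-th coefficient is a fixed real combination of $f_0,\dots,f_j$.

Each $z\in(0,e^{-\theta}]$ equals $\varphi(u)$ for some $0<u\le1-(\theta/2)^{1/\alpha}$. Truncating the series at order $K$ has error at most $Cu^K/(1-u)$. This is at most $2^{-k-1}\delta/A$ for some $K=(A\log(1/\delta))^{O(1)}$. The resulting operator fixes constants. ∎

Call a probability measure *$K$-matching* if it has the standard Gaussian moments up to degree $4K$. Call a real function *$(\Xi,S)$-band-limited* if it has the form
$$\Phi(y)=\Phi(0)+\int_{|\xi|\le\Xi}(e^{i\langle\xi,y\rangle}-1)\,d\mathfrak m(\xi),\qquad\int|\xi|\,d|\mathfrak m|\le S.$$

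**Lemma 5.** For $A,\Xi,S\ge2$ there is a multiplier $P$ of degree $K=(A\Xi\log(S/\delta))^{O(1)}$ with the following property. For every $A$-smooth map $U$, every $(\Xi,S)$-band-limited $\Phi$ and every $K$-matching $\nu$,
$$\|\Phi(PU)-P[\Phi(U)]\|_{L^2(\nu)}\le\delta,\qquad\|\Phi(U)-P[\Phi(U)]\|_2\le\delta.$$
Also $\|u-Pu\|_2\le\delta$ for every $A$-smooth scalar $u$.

*Proof.* Let $u$ be real, centred and $A$-smooth. Gaussian concentration gives $\|u\|_8\le CA$. By (1), for $0\le t\le\Xi$ the $k$-th derivatives of $u$, $e^{itu}$ and $ue^{itu}$ have norm at most $(1+|u|)(CA\Xi)^kk!^2$. So Lemma 4, with $CA^2\Xi$ in place of $A$, gives one multiplier $P$ that approximates all these functions within $\delta'=\delta/(CAS)$ in $L^4$.

Put $E_t=Pe^{itu}$ and
$$R_t=\partial_tE_t-i(Pu)E_t=i\big(P(ue^{itu})-(Pu)E_t\big).$$
Hölder's inequality gives $\|R_t\|_2\le CA\delta'$. Since $R_t$ is a polynomial of degree at most $2K$, it has the same norm in $L^2(\nu)$. Since $E_0=1$, we have pointwise
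$$E_t-e^{itPu}=\int_0^te^{i(t-s)Pu}R_s\,ds.$$
As $Pu$ is real, $\|E_t-e^{itPu}\|_{L^2(\nu)}\le CAt\delta'$. Integrating $(I-P)(iue^{isu})$ over $s$ also gives $\|e^{itu}-E_t\|_2\le t\delta'$.

Adding a constant to $u$ changes neither bound. Apply them with $u=\langle\xi/|\xi|,U\rangle$ and $t=|\xi|$, and integrate against $|\mathfrak m|$. ∎

**Constructing matching measures.** A $K$-matching measure on $\mathbb R^D$ with at most $(D+1)^{4K}$ atoms can be constructed in time $(D+1)^{O(K)}$ by standard Carathéodory pruning. In one dimension, round the $4K+1$ Gauss–Hermite nodes to $\operatorname{poly}(K)$ bits and solve the moment equations for the weights. The weights stay positive, since the original ones are at least $e^{-O(K)}$ and the nodes are $\Omega(K^{-1/2})$ apart. Then add one coordinate at a time. Each time, take the product measure and replace it by a basic nonnegative solution of the moment equations on its support.

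## 3. Deterministic evaluation of nested Gaussian integrals

Let $W_m$ be a function of blocks $y^0,\dots,y^m$ of total dimension at most $n$. Define
$$W_{i-1}(y)=\log\mathbb E_g\,e^{W_i(y,g)},\qquad y=(y^0,\dots,y^{i-1}).$$
Write $F_i=\nabla W_i=(F_i',f_i)$, where $f_i$ is the gradient in the last block $y^i$. Then
$$F_{i-1}(y)=\int F_i'(y,x)\,d\pi_y(x),\qquad d\pi_y\propto e^{W_i(y,x)-|x|^2/2}dx.\tag{2}$$

Let $\beta=\max_{i\ge1}\sup|f_i|_\infty$. Call a random vector $Y=(Y^0,\dots,Y^m)$ *admissible* if there are standard Gaussian vectors $G^1,\dots,G^m$ such that, for each $i\ge1$, the vector $G^i$ is independent of $(G^{<i},Y^{<i})$ and $|Y^i-G^i|_\infty\le\beta+1$.

**Theorem 6.** Fix $m$, $A$ and $\rho<1$, and assume the following.

- **(H1)** $|F_m|\le n$, and $F_1,\dots,F_m$ are $A$-smooth.
- **(H2)** $\|D_{y^i}f_i\|\le\rho$ everywhere, for $1\le i\le m$.
- **(H3)** For each $\delta\in(0,1/2)$, with $\Lambda=\log(n/\delta)$, there is a function $B\ge0$ with $\|D^2B\|\le n^A$ such that:
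  - (a) $\|B(Y)\|_2\le\delta$ for every admissible $Y$;
  - (b) $B$ is uniformly within $\delta$ of an $(A\Lambda^5,e^{A\Lambda^5})$-band-limited function, and each coordinate of $F_m$ is pointwise within $B+\delta$ of such a function;
  - (c) each coordinate of $F_m(y)$ can be computed within $B(y)+\delta$ in time $(n/\delta)^A$.

Then $F_0(0)$ can be computed deterministically within $\varepsilon$ in time $\exp(O(\log^c(n/\varepsilon)))$, where $c$ is absolute.

*Proof.* Constants $C$ depend only on $m,A,\rho$. We may assume that $\varepsilon$ is small, and it suffices to achieve error $C\varepsilon$. By (2), $|F_i|\le n$ for all $i$.

**Step 1: a scheme with Gaussian noise.** We use Picard iteration for Langevin dynamics, as in parallel sampling [ACV]. Put
$$h=(\varepsilon/n)^2,\quad T=\lceil h^{-1}\log(n/\varepsilon)\rceil,\quad r=\lceil C\log(n/\varepsilon)\rceil,\quad a_l=e^{-(l-1)h}-e^{-lh}.$$
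At level $i$, let $(G_s)_{-rT\le s\le0}$ be a stationary standard Ornstein–Uhlenbeck process in the space of $y^i$, sampled at times $sh$. Each $G_s$ is a linear function, of norm 1, of a standard Gaussian vector $\omega^i$ of dimension $\operatorname{poly}(n/\varepsilon)$.

Starting from $\bar F_m=F_m$, define
$$X_s^0=G_s,\qquad X_s^{k+1}=G_s+\sum_{l=1}^Ta_l\,\bar f_i(y,X^k_{s-l}),\tag{3}$$
$$H_i(y,\omega^i)=\bar F_i'(y,X_0^r),\qquad\bar F_{i-1}(y)=\mathbb E\,H_i(y,\omega^i).\tag{4}$$
Here $X_s^k=X_s^k(y,\omega^i)$ is defined for $0\le k\le r$ and $-(r-k)T\le s\le0$. Clearly $|\bar F_i|\le n$.

We show by downward induction that $\bar F_i$ and all $X_s^k$ are $C$-smooth and that $\sup|\bar F_i-F_i|\le C\varepsilon$.

Suppose $\bar F_i$ is $A'$-smooth and within $C\varepsilon$ of $F_i$. Both maps have bounded second derivatives, so their first derivatives differ by at most $C\sqrt\varepsilon$. Hence
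$$\|D_{y^i}\bar f_i\|\le\rho':=(1+\rho)/2.\tag{5}$$
Let $b_k$ be the supremum of $N_{X_s^k}(\cdot\,;t)$ over all points and all $s$. Separating the term $j=1$ in the proof of (1) gives
$$b_{k+1}\le(1+A')t+\rho'b_k+A'^2(t+b_k)^2$$
as long as $t+b_k\le1/A'$. For a sufficiently small constant $t$, induction gives $b_k\le2(1+A')t/(1-\rho')$ for all $k$. Thus $X_s^k$, $H_i$ and $\bar F_{i-1}$ are $C$-smooth.

The stationary Langevin diffusion with law $\pi_y$ satisfies
$$\mathsf X_t=\mathsf G_t+\int_0^\infty e^{-u}f_i(y,\mathsf X_{t-u})\,du,$$
where $\mathsf G$ is the stationary Ornstein–Uhlenbeck process driven by the same Brownian motion. Take $G_s=\mathsf G_{sh}$. For $|t-t'|\le h$ we have $\mathbb E|\mathsf X_t-\mathsf X_{t'}|\le Cn\sqrt h$. Therefore $e_k=\max_s\mathbb E|X_s^k-\mathsf X_{sh}|$ satisfies $e_0\le n$ and $e_{k+1}\le\rho e_k+C\varepsilon$. So $e_r\le C\varepsilon$, and (2) completes the induction.

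**Step 2: the algorithm.** Define *queries* recursively. The constant $0$ is a query of level 0. If $U$ is a query of level $i-1$, then each $(U,X_s^k(U,\omega^i))$ is a query of level $i$. We also allow, at most once in this construction, the addition of a constant vector of length at most $1/2$. A query built without this addition is *unshifted*.

Every query is a $C$-smooth function of $\omega^1,\dots,\omega^m$. Every query of level $m$ is admissible, by (3) and the bound $|\bar f_i|_\infty\le\beta+1/2$.

Let $\delta$ be an inverse polynomial in $n/\varepsilon$, to be fixed in Step 4. Take $P$ from Lemma 5, with the parameters in (H3b) and with a smoothness constant covering all queries $U$ and all $F_m(U)$. Its degree is $K=O(\Lambda^{O(1)})$, with an absolute exponent. Write $U^*=PU$.

The algorithm runs (3)–(4) with two changes:

- the law of $\omega^i$ is replaced by a $K$-matching measure $\nu_i$ of small support;
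- $F_m$ is replaced by the estimate in (H3c), projected onto the ball of radius $n$.

Denote the resulting maps by $\hat F_i$ and $\hat X_s^k$. The output is $\hat F_0(0)$. One evaluation of $\hat F_{i-1}$ makes $(n/\varepsilon)^{O(K)}$ calls to $\hat F_i$, which gives the stated running time. The operator $P$ is used only in the analysis.

**Step 3: the polynomials track the recursion under every matching measure.** We claim that for every query $U$ of level $i$ and every $K$-matching $\nu$,
$$\|\bar F_i(U^*)-P[\bar F_i(U)]\|_{L^1(\nu)}\le Cn\delta.\tag{6}$$

First let $i=m$, and let $\Phi_0$ be the band-limited approximation to $B$. Lemma 5 gives
$$\mathbb E_\nu B(U^*)\le2\delta+\mathbb E_\nu P[\Phi_0(U)]=2\delta+\mathbb E\,\Phi_0(U)\le4\delta.\tag{7}$$
Let $\phi$ be a coordinate of $F_m$ and $\Phi$ its band-limited approximation. In $L^1(\nu)$, the function $\phi(U^*)$ is within $5\delta$ of $\Phi(U^*)$, which is within $\delta$ of $P[\Phi(U)]$. The polynomial $P[\Phi(U)]-P[\phi(U)]$ has the same $L^2$ norm under $\nu$ as under the Gaussian measure. That norm is at most $4\delta$, by Lemma 5 and (H3a). This proves (6) for $i=m$.

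Now assume (6) at level $i$, and let $U$ have level $i-1$. Write $X_s^{k*}=P[X_s^k(U,\omega^i)]$. Apply $P$ to (3) and use (6) for the queries $(U,X^k_{s-l})$. This gives
$$X_s^{k+1\,*}=G_s+\sum_la_l\,\bar f_i(U^*,X_{s-l}^{k*})+\text{error},$$
where the error has $L^1(\nu)$ norm at most $Cn\delta$. Likewise $X_s^{0*}$ is within $n\delta$ of $G_s$. By the contraction (5),
$$\|X_s^k(U^*,\omega^i)-X_s^{k*}\|_{L^1(\nu)}\le Cn\delta\quad\text{for all }k,s.\tag{8}$$
Using (6) once more,
$$\|H_i(U^*,\omega^i)-P[H_i(U,\omega^i)]\|_{L^1(\nu)}\le Cn\delta.$$

Take $\nu$ so that $\omega^i$ is Gaussian and independent of the other variables. Integrating out $\omega^i$ proves (6) at level $i-1$.

We may instead give $\omega^i$ the law $\nu_i$, which does not change the integral of the polynomial. Hence the quadrature error
$$\Theta(y)=\mathbb E_{\nu_i}H_i(y,\cdot)-\bar F_{i-1}(y)$$
satisfies
$$\mathbb E_\nu|\Theta(U^*)|\le Cn\delta.\tag{9}$$

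**Step 4: the computed values stay close.** Let $\nu=\nu_1\otimes\dots\otimes\nu_m$. We claim that there are numbers $1\le M_i\le\operatorname{poly}(n/\varepsilon)$, independent of $\delta$, with the following property. For every unshifted query $U$ of level $i$ there is a function $\mathcal R_U\ge0$ of $\omega^1,\dots,\omega^i$ such that
$$|\hat F_i(U^*+v)-\bar F_i(U^*+v)|\le M_i|v|^2+\mathcal R_U\ \text{ for all }v,\qquad\mathbb E_\nu\mathcal R_U\le M_i\sqrt\delta.\tag{10}$$

For $i=m$ this follows from (H3c), (7) and
$$B(y+v)\le B(y+v)+B(y-v)\le2B(y)+n^A|v|^2.$$

Assume (10) at level $i$. Let $U$ be unshifted of level $i-1$, and put $y=U^*+v$.

The map $\Theta$ is $C$-smooth and bounded by $2n$. Apply (9) to $U$ and to its shifts by $\sqrt\delta$ in each coordinate direction. Finite differences give $\mathbb E_\nu\|D\Theta(U^*)\|\le Cn^2\sqrt\delta$. Treating $|v|\le1$ and $|v|>1$ separately, we also have
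$$|\Theta(y)|\le|\Theta(U^*)|+\|D\Theta(U^*)\|+Cn|v|^2.\tag{11}$$

It remains to compare $\hat F_i'(y,\hat X_0^r)$ with $H_i(y,\omega^i)$. Put
$$\mathcal S=\delta+\sum_{k,s}\Big(\mathcal R_{(U,X_s^k)}+|X_s^k(U^*,\omega^i)-X_s^{k*}|\Big).$$
By (8) and (10), $\mathbb E_\nu\mathcal S\le\operatorname{poly}(n/\varepsilon)\sqrt\delta$. The term $\delta$ absorbs rounding errors of that size in each step of the algorithm.

Let $d_k=\max_s|\hat X_s^k(y,\omega^i)-X_s^k(y,\omega^i)|$. The point $(y,\hat X_s^k)$ is within $C|v|+\mathcal S+d_k$ of $(U^*,X_s^{k*})$. Put $\eta=C'M_i(|v|^2+\mathcal S)$ for a large constant $C'$.

If $\eta\le(1-\rho')^2/(12M_i)$, then $\mathcal S\le1$, and (5) and (10) give
$$d_{k+1}\le\rho'd_k+3M_id_k^2+\eta.$$
By induction $d_k\le2\eta/(1-\rho')$, so $|\hat F_i'(y,\hat X_0^r)-H_i(y,\omega^i)|\le C\eta$. For larger $\eta$, use the trivial bound $Cn$. In both cases the difference is at most $CnM_i^2(|v|^2+\mathcal S)$. Averaging over $\omega^i\sim\nu_i$ and adding (11) proves (10) at level $i-1$.

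At level 0 we obtain $|\hat F_0(0)-\bar F_0(0)|\le M_0\sqrt\delta$. Take $\delta=(\varepsilon/M_0)^2$. ∎

### Proof of Theorem 2

Adding a multiple of the identity to $J$ changes the partition function by a known factor. So assume $(\kappa/4)I\preceq J\preceq(1-\kappa/4)I$. Following [BB], set
$$W_1(y^0,y^1)=\sum_v\log\big(2\cosh(h+y^0+J^{1/2}y^1)_v\big).$$
Then $e^{W_0(y^0)}$ is the partition function with field $h+y^0$. Thus $F_0(0)$ is the vector of magnetizations.

The map $F_1$ is coordinatewise $\tanh$ composed with affine maps of bounded linear part. This gives (H1), with $2n$ in place of $n$. Condition (H2) holds with $\rho=\|J\|$. Condition (H3) holds with $B=0$: truncate
$$\tanh u=\int_0^\infty\frac{\sin\xi u}{\sinh(\pi\xi/2)}\,d\xi$$
at $\xi=C\Lambda$. The field $h$ affects only the phases and the constant term in the representation.

So we can estimate a marginal within $\varepsilon/(Cn)$. Pin that spin to its apparently likelier value, and repeat. Pinning replaces $J$ by a principal submatrix and changes $h$, so the hypotheses persist. The partition function equals the weight of the final configuration divided by the product of the $n$ conditional probabilities, each at least $1/3$. ∎

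## 4. Arbitrary fields on a separated set

We return to systems satisfying (S1)–(S3). Arbitrary external fields can destroy the gap. We show that fields on well-separated vertices are harmless. In this section constants depend only on $q,\Delta,b,\gamma$.

**Proposition 7.** There are constants $R\ge4$ and $C_0$ with the following property. Let $\tau$ be feasible, and let $I$ be a set of unpinned vertices at pairwise distances greater than $R$. For $v\in I$, let $\mathcal L_v$ be the set of spins at $v$ that extend $\tau$ feasibly. Put
$$\Psi(\lambda)=\log\sum_{x\text{ extends }\tau}w(x)\prod_{v\in I}\lambda_v(x_v).$$
Suppose that $\lambda_v\in[0,q]^q$ and $\sum_{a\in\mathcal L_v}\lambda_v(a)\ge1/2$ for all $v\in I$. Then $|\nabla\Psi(\lambda)|_\infty\le C_0$, and $\nabla\Psi$ is $C_0$-smooth at $\lambda$.

*Proof.* By continuity we may assume that all $\lambda_v(a)>0$. For $v\in I$, let $\xi_v$ be the configuration on the unpinned vertices at distance exactly 2 from $v$. Consider the factors containing $v$ or an unpinned neighbour of $v$. Let $z_v(a,\xi_v)$ be their product, summed over the spins of those neighbours, with $x_v=a$.

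For $a\notin\mathcal L_v$ we have $z_v=0$. For $a\in\mathcal L_v$, resetting the neighbours one at a time by (S2) shows that
$$1/C\le z_v(a,\xi_v)\le C\quad\text{for every }\xi_v.\tag{12}$$

For $s\in\prod_{v\in I}\mathcal L_v$, write $\mathbb E_s$ for expectation under $\mu^{\tau\cup s}$. Let $s^{va}$ be $s$ with the spin at $v$ changed to $a$. Let $f_{va}$ be $z_v(a,\xi_v)/z_v(s_v,\xi_v)$, normalized so that $\mathbb E_sf_{va}=1$. By (12) it is bounded. It is the density of the law of $\xi=(\xi_v)_v$ given $s^{va}$ with respect to its law given $s$.

Let $\varpi$ be the law of $x_I$ under $\mu^\tau$ tilted by the fields $\lambda$. For $u\ne v$,
$$\frac{\varpi(s^{ua,va'})\,\varpi(s)}{\varpi(s^{ua})\,\varpi(s^{va'})}=\mathbb E_s[f_{ua}f_{va'}]=:1+H_{ua,va'}.\tag{13}$$
Set the diagonal blocks of the matrix $H=H(s)$ to zero.

**Step 1: for any $\eta>0$, a large enough $R$ gives $\|H(s)\|\le\eta$ for all $s$.**

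Work under $\mu^{\tau\cup s}$. Let $\Pi_uf$ be $f$ minus its conditional expectation given the spins other than that at $u$. Put $L=\sum_u\Pi_u$ and $\mathcal E(f)=\langle f,Lf\rangle$.

The projection $\Pi_u$ annihilates functions that do not depend on $u$. Otherwise it at most doubles the supremum norm and adds at most $\Delta$ variables. Hence $\|L^kf_{va}\|_\infty\le C^{k+1}k!$. So the spectral measure $\varrho$ of $f_{va}-1$ satisfies $\int te^{2c_1t}d\varrho\le C$ for some constant $c_1>0$. By (S3), it is supported in $[\gamma,\infty)$.

Polynomials times $e^{-c_1t}$ are dense in $C_0[0,\infty)$. So for any $\eta'>0$ there is a polynomial $p$ with $p(0)=1$ and $|p(t)|\le\eta'e^{c_1t}$ for $t\ge\gamma$. Then $g_{va}=p(L)f_{va}$ has $\mathcal E(g_{va})\le C\eta'^2$. It depends only on the ball of radius $2+\deg p$ about $v$.

Take $R=2\deg p+6$, so that these balls are disjoint. The difference $g_{va}-f_{va}$ is a sum of terms $\Pi_u(\cdot)$ with $u$ in the ball about $v$. It is therefore orthogonal to every function of the spins outside that ball. So $H$ is also the off-block-diagonal part of the covariance matrix of the $g_{va}$.

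By (S3) and disjointness,
$$\operatorname{Var}_s\Big(\sum_{v,a}\alpha_{va}g_{va}\Big)\le\gamma^{-1}\sum_v\mathcal E\Big(\sum_a\alpha_{va}g_{va}\Big)\le C\eta'^2|\alpha|^2.$$
Hence $\|H\|\le C\eta'^2$.

**Step 2: for small $\eta$, the Glauber generator of $\varpi$ has gap at least $1/2$.**

We use the discrete Bochner method [BCDP]. In this step $\Pi_u$, $L$ and $\mathcal E$ refer to $\varpi$. At a point $s$, let $\pi_{ua}$ be the conditional probability of spin $a$ at $u$, and let $d_{ua}=f(s)-f(s^{ua})$. Then
$$\Pi_uf=\sum_a\pi_{ua}d_{ua},\qquad\mathcal E(f)=\tfrac12\mathbb E\sum_{u,a}\pi_{ua}d_{ua}^2.$$
Let $\mathsf P$ be the block-diagonal matrix with $\mathsf P_{ua,ua'}=\pi_{ua'}$. For $u\ne v$, define entrywise
$$\Omega_{ua,va'}=\frac{\big(1+(H\mathsf P^{\mathsf T})_{ua,va'}\big)\big(1+(\mathsf PH)_{ua,va'}\big)}{\big(1+(\mathsf PH\mathsf P^{\mathsf T})_{ua,va'}\big)^3}.$$

Condition on the spins outside $\{u,v\}$. Let $p$ be the resulting joint law at $u,v$, with marginals $p_u,p_v$. By (13), $p(a,a')\propto\pi_{ua}\pi_{va'}(1+H_{ua,va'})$. Since $H_{ua,va'}=0$ when $a=s_u$ or $a'=s_v$, this gives
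$$p(s_u,s_v)\,\pi_{ua}\pi_{va'}\,\Omega_{ua,va'}=p_u(s_u)p_v(s_v)p_u(a)p_v(a').$$
So the conditional expectation of $\sum_{a,a'}\Omega_{ua,va'}\pi_{ua}\pi_{va'}d_{ua}d_{va'}$ equals $\langle\Pi_uf,\Pi_vf\rangle$ computed for the product measure $p_u\otimes p_v$. There the two projections commute, so it is nonnegative. Therefore
$$\|Lf\|_2^2\ge\mathcal E(f)+\mathbb E\sum_{u\ne v}\sum_{a,a'}(1-\Omega_{ua,va'})\,\pi_{ua}d_{ua}\,\pi_{va'}d_{va'}.$$

The matrix with entries $1-\Omega_{ua,va'}$ and zero diagonal blocks equals
$$3\mathsf PH\mathsf P^{\mathsf T}-H\mathsf P^{\mathsf T}-\mathsf PH$$
plus a remainder. The entries of the remainder in block $(u,v)$ are $O(\|H_{uv}\|_{\rm HS}^2)$, so its row and column sums are $O_q(\eta^2)$. The whole matrix thus has norm $O_q(\eta)$.

Hence $\|Lf\|_2^2\ge\mathcal E(f)/2$ for small $\eta$. The chain is irreducible, so its gap is at least $1/2$. This fixes $\eta$ and $R$.

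**Step 3: a Poincaré inequality for $\xi$.**

Encode each $\xi_v$ as a standard basis vector in its own block of coordinates. Let $\mathcal D$ be the set of differences of two basis vectors from the same block. For a polynomial $\phi$, put $g(s)=\mathbb E_s\phi(\xi)$. Then $g(s^{va})-g(s)=\operatorname{Cov}_s(\phi,f_{va})$.

By Step 1, the covariance matrix of the $f_{va}$ has bounded norm. So
$$\sum_{v,a}(g(s^{va})-g(s))^2\le C\operatorname{Var}_s\phi.$$
Step 2 now gives $\operatorname{Var}_\varpi g\le C\,\mathbb E\operatorname{Var}_s\phi$. By the law of total variance and (S3), the tilted measure satisfies
$$\operatorname{Var}\phi(\xi)\le C\,\mathbb E\operatorname{Var}_s\phi\le C\sum_{d\in\mathcal D}\mathbb E\,|\phi(\xi+d)-\phi(\xi)|^2.\tag{14}$$

**Step 4: higher derivatives.**

We iterate (14) on Appell polynomials, a device used for Poincaré measures in [LL]. Let $\Gamma(h)=\log\mathbb Ee^{\langle h,\xi\rangle}$. For a symmetric $k$-tensor $T$, put
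$$\phi_T(\xi)=\frac1{k!}\big\langle T,D_h^ke^{\langle h,\xi\rangle-\Gamma(h)}\big\rangle\Big|_{h=0},\qquad\alpha_k=\sup_{\|T\|_{\rm HS}=1}\|\phi_T\|_2.$$
For $k\ge1$ we have $\mathbb E\phi_T=0$ and
$$\phi_T(\xi+d)-\phi_T(\xi)=\sum_{j=1}^k\frac1{j!}\phi_{T[d^{\otimes j}]}(\xi),$$
where brackets denote contraction. Tensors $d^{\otimes j}$ from different blocks are orthogonal, so $\sum_d\|T[d^{\otimes j}]\|_{\rm HS}^2\le C2^j\|T\|_{\rm HS}^2$.

By (14) and Minkowski's inequality,
$$\alpha_k\le C\sum_{j=1}^k\frac{2^{j/2}}{j!}\alpha_{k-j}.$$
Since $\alpha_0=1$, this gives $\alpha_k\le C_1^k$ for a constant $C_1$. Moreover,
$$\big\langle T,D^k\langle u,\nabla\Gamma\rangle(0)\big\rangle=k!\operatorname{Cov}(\langle u,\xi\rangle,\phi_T).$$
Hence $\|D^k\nabla\Gamma(0)\|\le k!\,C_1^{k+1}$. Also $|\nabla\Gamma|_\infty\le1$.

Finally, $\Psi(\lambda')=\Psi(\lambda)+\Gamma(h(\lambda'))$, where the coordinate of $h$ indexed by $v$ and a value $\zeta$ of $\xi_v$ is
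$$\log\frac{\sum_a\lambda'_v(a)z_v(a,\zeta)}{\sum_a\lambda_v(a)z_v(a,\zeta)}.$$
By (12), $h$ is local and $C$-smooth at $\lambda$. So is $(\lambda',p)\mapsto Dh(\lambda')^{\mathsf T}p$ at points $(\lambda,p)$ with $|p|_\infty\le1$. Apply (1) to $\nabla\Psi=Dh^{\mathsf T}\,\nabla\Gamma(h)$. ∎

## 5. Proof of Theorem 1

Pinning preserves (S1)–(S3). By the self-reduction used for Theorem 2, it suffices to estimate one marginal $\mu(x_{v_0}=a_0)$ to additive error $\varepsilon/(Cn)$.

We construct a martingale of external fields, driven by Gaussian variables, that ends with most vertices exactly pinned. A vertex starts to move only after all earlier vertices near it are pinned. The vertices carrying intermediate fields are then always separated, so Proposition 7 applies.

Fix a $C$-smooth cutoff $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[1/2,\infty)$.

### 5.1 A slow martingale that gets absorbed

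Let $Q=q!$, and let $\epsilon_0>0$ be a small constant. We need $C$-smooth functions $\zeta_1,\dots,\zeta_Q:\mathbb R\to[-1/(4Q),1]$ with a common period $T_0$ such that:

- at each point at most one of them is nonzero;
- each has Gaussian mean zero, and $|\zeta_z'|,|\zeta_z''|\le\epsilon_0$;
- each equals 1 on an interval of length 7.

To construct them, take a bump $0\le\psi\le1$ supported in $[0,1]$ and equal to 1 on $[1/4,3/4]$. Let $\psi_k$ be the periodization of $\psi(y/S-k)$ with period $T_0=8QS$. Put $\zeta_z=\psi_{Q+z}-c_z\psi_z$, where $c_z$ makes the Gaussian mean zero. As $S\to\infty$, both $c_z$ and the first two derivatives tend to zero. So a large constant $S$ works.

Also fix $T_0$-periodic $C$-smooth bumps $0\le\kappa_z\le1$, supported in $\{\zeta_z=1\}$ and equal to 1 on an interval of length 5.

Let $N$ be a large constant. For $y\in\mathbb R^N$, let $p^0$ be the uniform probability vector on $[Q]$, and set
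$$p^t=p^{t-1}+\sum_z\chi(Qp_z^{t-1})\,\zeta_z(y_t)\,(e_z-p^{t-1}),\qquad s(y)=\sum_{t,z}\chi(Qp_z^{t-1}/2)\,\kappa_z(y_t).$$
Here $e_z$ is a basis vector. The following properties are immediate.

- Each $p^t$ is a probability vector, and $(p^t)$ is a martingale when $y$ is Gaussian.
- Each $e_z$ is absorbing. If $s(y)>0$, then $p^N$ is one of the $e_z$.
- If for some $t,z$ we have $p_z^{t-1}\ge1/Q$ and $\kappa_z(y_t)=1$, then $s(y)\ge1$.

### 5.2 The fields

Put $S_0=\{v_0\}$. Greedily partition the other vertices into boundedly many classes $S_1,\dots,S_M$, each with pairwise distances greater than $R$. Write $u\prec v$ if $u$ lies in an earlier class than $v$ and within distance $R$ of it.

Attach a scalar $y^0$ to $v_0$, and set
$$\lambda_{v_0}(a)=1+\tfrac12\sin(2\pi y^0/T_0)\,\mathbf 1[a=a_0],\qquad\sigma_{v_0}=0.$$
Attach $y_v\in\mathbb R^N$ to every other vertex, with associated sequence $p_v^t$, and define
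$$\theta_v=\prod_{u\prec v}\chi(\sigma_u),\qquad\sigma_v=s(y_v)\prod_{u\prec v}\chi(\sigma_u/2).$$
Call $v$ *pinned* if $\sigma_v>0$, and *ready* if all $u\prec v$ are pinned. Both are open conditions on $y$.

We define the fields at $v\ne v_0$, and the spins of pinned vertices, class by class. If $v$ is not ready, put $\lambda_v^t\equiv1$. If $v$ is ready, let $\mathcal L_v$ be the set of spins at $v$ for which no factor consisting of $v$ and earlier vertices vanishes. It is nonempty by (S2). Split $[Q]$ by a fixed rule into equal parts $Q_a$, $a\in\mathcal L_v$, and put $Q_a=\emptyset$ for other $a$. Set
$$\lambda_v^t(a)=1-\theta_v+\theta_v|\mathcal L_v|\sum_{z\in Q_a}p^t_{v,z}.\tag{15}$$
If $v$ is pinned, then $\theta_v=1$ and $p_v^N$ is a basis vector. So $\lambda_v^N$ is supported on one spin in $\mathcal L_v$, which we call the spin of $v$. These spins and lists are locally constant where they are defined. Every quantity at $v$ depends only on variables attached within distance $RM$ of $v$.

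Order the blocks $(y_{v,t})_{v\in S_j}$ lexicographically in $(j,t)$. There are $m=MN$ of them. At stage $i=(j,t)$, use the final fields on the classes before $S_j$, the fields $\lambda_v^t$ on $S_j$, and the field 1 on later classes. At stage 0 only $v_0$ carries a field. Let
$$W_i=\log\sum_xw(x)\prod_v\lambda_v(x_v).$$

These functions satisfy $e^{W_{i-1}}=\mathbb E\,e^{W_i}$, where the expectation is over a Gaussian block $i$. Indeed, the sum is affine in each field, and the coordinates of the block are independent. For $t>1$, apply the martingale property. For $t=1$, the mean of (15) is 1 on $\mathcal L_v$. When $v$ is ready, spins outside $\mathcal L_v$ contribute nothing, because its earlier neighbours are pinned.

Moreover, $W_0'(0)=(\pi/T_0)\,\mu(x_{v_0}=a_0)$. It remains to check the hypotheses of Theorem 6, with $Cn$ in place of $n$. The constants are chosen in the order $R,M,\epsilon_0,N$.

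### 5.3 Conditions (H1) and (H2)

Fix a stage $(j,t)$ and a point $y$. Let $\tau$ consist of the pinned vertices in the classes before $S_j$. It is feasible, because the last vertex of any factor inside it took a spin from its list. Let $I$ consist of $v_0$ and the other ready vertices in classes up to $S_j$ that are not in $\tau$.

The set $I$ is separated as Proposition 7 requires. Vertices of one class are far apart, and if $u\prec v\in I$, then $u$ belongs to $\tau$.

The neighbours of $v\in I$ that lie in $\tau$ are exactly its earlier neighbours, since an unpinned vertex prevents its later neighbours from being pinned. So $\mathcal L_v$ is the list in Proposition 7. By (15), $\sum_{a\in\mathcal L_v}\lambda_v(a)=|\mathcal L_v|\ge1$. At $v_0$ this sum is at least $1/2$.

Every field outside $I$ is constant near $y$. This is clear on $\tau$ and on later classes. If $v$ is not ready, then $\theta_v$ vanishes near $y$, because $\chi$ vanishes near 0. Thus near $y$,
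$$W_i=\text{const}+\Psi\big((\lambda_v)_{v\in I}\big).$$
In particular $W_i$ is finite. The maps $y\mapsto\lambda$ and $(y,p)\mapsto D\lambda(y)^{\mathsf T}p$ are local, and are $C$-smooth when $|p|_\infty\le C_0$. By Proposition 7 and (1), $F_i$ is $C$-smooth and $|F_i|_\infty\le C$. This proves (H1).

Within the current block, $y_{v,t}$ affects only $\lambda_v$, with first and second derivatives $O_q(\epsilon_0)$. So $|f_i|_\infty$ and $\|D_{y^i}f_i\|$ are $O_q(C_0\epsilon_0)$, *independently of $N$*. Choose $\epsilon_0$ to make both at most $1/2$. This proves (H2) and gives $\beta\le1$.

### 5.4 Condition (H3)

Put $o_v=1-\chi(\sigma_v)$. Given $y$, declare each vertex *open* independently with probability $o_v$. Note that $o_v<1$ implies that $v$ is pinned.

Fix a vertex $u$, and let $D_0$ be the ball of radius $RM$ about it. Consider the component of $u$ in the union of $D_0$ and the open vertices. It equals a given connected set $D\supseteq D_0$ with probability
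$$P_D(y)=\prod_{v\in D\setminus D_0}o_v\prod_{v\in\partial D}(1-o_v),$$
where $\partial D$ is the outer vertex boundary. Let $k=\lceil C\Lambda\rceil$ and
$$\Sigma_u=\sum_{|D|\le k}P_D,\qquad B=C\sum_u(1-\Sigma_u).$$
Each $\Sigma_u$ is a multi-affine function of $(o_v)\in[0,1]^V$ with values in $[0,1]$. Hence $B\ge0$ and $\|D^2B\|\le\operatorname{poly}(n)$, uniformly in $k$.

**Part (a).** Let $Y$ be admissible. Call $v\ne v_0$ *bad* if $s(Y_v)<1$.

Before step $t$ at $v$, choose $z$ maximizing $p_{v,z}^{t-1}$. We have $|Y_{v,t}-G_{v,t}|\le2$. So if $G_{v,t}$ falls in the middle unit of a fixed length-5 interval on which $\kappa_z=1$, then $v$ is not bad. Given the earlier blocks, these events are independent over the vertices of the class, and each has probability at least a constant $c_2>0$ independent of $N$. Hence any specified $l$ vertices are all bad with probability at most $(1-c_2)^{Nl}$.

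By induction on the class, if neither $v_0$ nor a bad vertex lies within distance $RM$ of $v$, then $\sigma_v\ge1$ and $o_v=0$.

Let $\Delta_*$ bound the size of a ball of radius $RM$. A component with more than $k$ vertices contains a connected $k$-set through $u$, and there are at most $(e\Delta)^k$ such sets. Each vertex of this set is within distance $RM$ of $u$, of $v_0$ or of a bad vertex. So its $RM$-neighbourhood, which has at most $\Delta_*k$ vertices, contains at least $k/\Delta_*-2$ bad ones. For $k\ge4\Delta_*$ and a sufficiently large constant $N$,
$$\mathbb E\,[1-\Sigma_u(Y)]\le(e\Delta)^k\,2^{\Delta_*k}\,(1-c_2)^{N(k/\Delta_*-2)}\le e^{-k}.$$
Hence $\|B(Y)\|_2\le Cne^{-k/2}\le\delta$.

**Part (c).** Let $\phi$ be the coordinate of $F_m$ corresponding to a variable attached to $u$. Then $|\phi-\Sigma_u\phi|\le B$.

Where $P_D>0$, all of $\partial D$ is pinned. So $e^{W_m}$ factors into a sum over spins in $D$ and a sum over spins outside $D$. Only the first factor depends on the variables at $u$. Thus $P_D\phi$ depends on at most $Ck$ variables, and it can be evaluated by enumerating $[q]^D$. Summing over the at most $C^k$ sets $D$ computes $\Sigma_u\phi$ within $\delta$ in time $\operatorname{poly}(n/\delta)$.

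**Part (b).** Each $P_D$ and each $P_D\phi$ is a bounded $T_0$-periodic function of at most $Ck$ variables. It is a product of at most $Ck$ functions that are $C$-smooth, all but one of them bounded by 1. By (1) it is $Ck^2$-smooth.

Integration by parts bounds its Fourier coefficient at frequency $\xi\ne0$ by
$$\inf_{j\ge0}\,C(Ck^2)^jj!^2|\xi|^{-j}\le C\exp\big(-\sqrt{|\xi|}/(Ck)\big).$$
There are at most $(CT)^{Ck}$ frequencies of length at most $T$, for $T\ge1$. Truncate all these series at $|\xi|\le A\Lambda^5$, with $A$ a large constant. This changes $B$ and $\Sigma_u\phi$ by at most $\delta$. The retained coefficients, weighted by $|\xi|$, have total absolute value $e^{O(\Lambda^2)}$. This proves (b).

Theorem 6 now applies, and Theorem 1 follows. ∎

## 6. Proof of Corollary 3

Conditions (S1) and (S2) are clear. For completeness we verify (S3) by the Bochner argument of [Ha]. Fix a feasible pinning.

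For colourings, let $L=\sum_vL_v$ be the positive generator in which every valid recolouring has rate 1, and let $\mathcal E(f)=\langle f,Lf\rangle$. Then $L_v=k_v\Pi_v$, where $k_v\ge q-\Delta$ is the number of available colours. So $\sum_v\|L_vf\|_2^2\ge(q-\Delta)\mathcal E(f)$.

Expand $\sum_{u\ne v}\langle L_uf,L_vf\rangle$ over pairs of moves. Pairs that can be performed together group into squares of four colourings. Each square contributes a positive multiple of a squared mixed difference.

The remaining pairs give two adjacent vertices the same new colour $a$. Let $d_a$ be the vector of increments of $f$ under valid recolourings to $a$, with zeros elsewhere, and let $A_G$ be the adjacency matrix. These pairs contribute
$$\mathbb E\sum_a\langle d_a,A_Gd_a\rangle\ge-2\vartheta\,\mathcal E(f).$$
Hence $\|Lf\|_2^2\ge(q-\Delta-2\vartheta)\mathcal E(f)\ge\mathcal E(f)$. The chain is irreducible, since $q\ge\Delta+2$ whenever $G$ has an edge. So (S3) holds with $\gamma=1/q$, which proves part 1.

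A line graph has $\vartheta\le2$, and the line graph of $G$ has degree at most $2\Delta-2$. This gives part 2.

For the hard-core model, use insertion rate $z$ and deletion rate 1. The same computation gives
$$\|Lf\|_2^2\ge(1+z-z\vartheta)\mathcal E(f)\ge\kappa\,\mathcal E(f),$$
recovering the gap of [CCCYZ]. So (S3) holds with $\gamma=\kappa/(1+z)$. ∎
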